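\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathbb M}
\newcommand{\LL}{\mathbb L}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\Pt}{\mathcal P_t}
\newcommand{\Tb}{\overline T}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sect}[1]{\par\bigskip\bigskip\noindent\textbf{#1}\par\nobreak\medskip}
\newcommand{\pg}[1]{\par\medskip\noindent #1.~--- }
\newenvironment{stat}[1]{\par\medskip\noindent\textsc{#1}.~--- \itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent\textit{Proof}: }{\hfill$\square$\par\medskip}

\begin{document}
\begin{center}
{\Large\bf One toric chart for the bad reduction\\[1mm] of some Shimura varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
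\end{center}

\sect{1. --- Statement of the main result}

Fix a prime $p$ and a Shimura variety $S_K(G,\mu)$ of one of the following two kinds. In the \emph{unitary case}, $G$ is the similitude group of a hermitian space of signature $(r,n-r)$ over an imaginary quadratic field in which $p$ splits, and $K_p$ is any parahoric subgroup. In the \emph{symplectic case}, $G=\mathrm{GSp}_{2g}$ and $K_p$ is any parahoric subgroup of the Siegel parahoric. Let $\mathcal S$ be the modular model of Rapoport and Zink ([RZ]) over $\Z_{(p)}$. A \emph{resolution} of a $\Z_{(p)}$-scheme is a proper morphism to it which is an isomorphism over $\Q$.

Semi-stable or toroidal resolutions are known in a number of cases:
\begin{itemize}
\item[--] for Siegel varieties with Iwahori level, in genus $2$ (de Jong) and in genus $3$ (Genestier, [G~1]);
\item[--] for the Siegel parahoric and its unitary analogue (Faltings, [F~1]), and for $r\le3$ or $g\le3$ (Faltings, [F~2]);
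\item[--] for $n=5$, $r=2$ and Iwahori level, by means of Mustafin varieties (Gora, [Go]);
\item[--] at maximal parahoric level and for odd $p$, for a wider class of groups, possibly after an extension of the base (Yang, Zachos and Zhao, [YZZ~1]; see also [YZZ~2]).
\end{itemize}

The general statement is due to Genestier ([G~2]). He derives it from the smoothness, over a toric stack, of Lafforgue's compactification of $\mathrm{PGL}_r^{N+1}/\mathrm{PGL}_r$ and of its parabolic analogue. Lafforgue later found that this smoothness holds for $N\le2$ or $r=2$, but not in general (erratum to [L~1], and [L~2]). I know of no other proof of the general statement; compare the list of known cases in [YZZ~1, \S2]. We give here a direct and elementary one.

\begin{stat}{Theorem A}
In both cases, $\mathcal S$ admits a canonical projective resolution which is log-smooth over $\Z_{(p)}$.
\end{stat}

\noindent\textit{Remark}: We also obtain the stronger toroidal property asserted in [G~2] (see 2.1.1), and with it a semi-stable resolution over some $\Z_{(p)}[p^{1/\nu}]$. At Iwahori level one can take $\nu=1$, for every signature and every genus (4.3). The word ``canonical'' means that no choice is made beyond the data which define the local model (4.1).

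\medskip
The only fact about $\mathcal S$ that we use is the local model diagram ([dJ], [RZ, ch.~3])
\[
\mathcal S\longleftarrow\mathcal T\longrightarrow\M_p .
\]
Here $\M_p$ is the local model, a projective scheme attached to a chain of lattices (it is recalled in 2.2 and 2.3). The smooth affine group scheme $\K$ of the parahoric acts on it through automorphisms of the chain. The left arrow is a $\K$-torsor, and the right arrow is smooth and $\K$-equivariant. Theorem A will be deduced from its local counterpart.

\begin{stat}{Theorem B}
In both cases, $\M_p$ admits a canonical projective $\K$-equivariant resolution which is log-smooth over $\Z_{(p)}$.
\end{stat}

In section 2 we define the resolution. In the unitary case it is the normalized closure of the Grassmannian in a product of projective spaces, and it is covered by the translates of a single affine chart. We reduce both theorems to the statement that this chart is toric.

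In section 3 we compute the chart. The only identity needed is the three-term Pl\"ucker relation.

Section 4 contains remarks on the construction, and the semi-stable resolutions.

\medskip
Several ingredients come from elsewhere. The parameter $t$ and the formalism of 2.1 are those of [G~2]. The passage from the unitary to the symplectic case by diagonalizing a matrix is an idea of Faltings ([F~2], see [G~2, 2.3.6]). Lattices in an exterior power are used for this problem in [Go]. Our Pl\"ucker coordinates form the ``rectangles cluster'' of the Grassmannian. The monomials (a), (b), (d) of 3.2 are the terms of its superpotential, whose tropicalization gives the Gelfand--Tsetlin polytope ([MR], [RW]). Together with (c), they are a form of the rhombus inequalities of [KT], which are related to configurations of lattices in [Kam] and [GS]. No result of these papers is assumed below.

\sect{2. --- Reduction to one chart}

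\pg{2.1}Toroidal diagrams

\medskip
We work over $\mathbb A^1_t=\Spec\Z[t]$. An index $p$ denotes base change along $\Z[t]\to\Z_{(p)}$, $t\mapsto p$. Let $T\subset\Tb$ be a normal embedding of a split torus over $\Z$. Suppose that $t$ is a non-trivial character of $T$, regular on $\Tb$, whose kernel $T'$ is a torus. Let $B$ be $\mathbb A^1_t$ or $\Spec\Z_{(p)}$, with the log structure defined by $t$.

\begin{stat}{Definition 2.1.1}
A toroidal diagram for a $B$-scheme $X$ consists of a $T'$-torsor $X^\vee\to X$ and a smooth $T'$-equivariant $B$-morphism $\phi:X^\vee\to\Tb\times_{\mathbb A^1_t}B$. It is invariant under a group acting on $X$ if the action is lifted to the torsor and leaves $\phi$ invariant.
\end{stat}

A resolution with such a diagram is ``toroidal and strongly log-smooth'' in the sense of [G~2, 2.2.6]. We shall often use that a morphism is smooth as soon as its composite with a smooth surjection onto its source is smooth.

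\begin{stat}{Proposition 2.1.2}
a) A $B$-scheme with a toroidal diagram is flat and log-smooth over $B$.

b) Let $X\to\M_p$ be a $\K$-equivariant resolution with a $\K$-linearized ample line bundle and a $\K$-invariant toroidal diagram. Then $\K\backslash(\mathcal T\times_{\M_p}X)$ is a projective resolution of $\mathcal S$, and it has a toroidal diagram.
\end{stat}

\begin{pf}
a) Group the monomials of an affine toric chart of $\Tb$ by their class modulo $t^{\Z}$. This writes its ring as a direct sum of $\Z[t]$-modules isomorphic to $\Z[t]$ or $\Z[t,t^{-1}]$. Hence $X^\vee$ and $X$ are flat over $B$.

A toric morphism is log-smooth when the map of character groups is injective with torsion-free cokernel ([K, 3.5]). This applies to $\Tb\to\mathbb A^1_t$, so $X^\vee$ is log-smooth over $B$ for the log structure pulled back by $\phi$. The torsor has sections Zariski-locally. A change of section multiplies the pulled-back characters by units and does not change $t$, so the log structure descends to $X$. Locally $X$ is then a retract of the log scheme $X^\vee$ over $B$, and it inherits the infinitesimal lifting property. (A similar argument is attributed to I.~Vidal in [G~2].)

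b) The ample bundle makes descent along $\mathcal T\to\mathcal S$ effective. The torsor $\mathcal T\times_{\M_p}X^\vee$ descends as well, and so does its smooth invariant morphism to $\Tb_p$.
\end{pf}

\pg{2.2}The unitary case

\medskip
We write $(a,b]$ for the set of integers $s$ with $a<s\le b$. Put $m=n-r$. We assume $m,r>0$, since otherwise the local model is the base. The parahoric is given by a partition of $n$, or equivalently by the set of its partial sums
\[
C=\{0=c_0<c_1<\dots<c_{N+1}=n\}.
\]
Let $\V_0$ be the free $\Z[t]$-module on $e_1,\dots,e_n$, and put $e_{s+n}=te_s$. Let $\V_i$ be the submodule spanned by the $e_s$ with $s>c_i$, so that $\V_0\supset\dots\supset\V_{N+1}=t\V_0$.

The scheme $\M_t$ classifies families of subbundles $\omega_i\subset\V_i\otimes\mathcal O$ of rank $r$ such that $\omega_i$ maps into $\omega_{i-1}$, and $\omega_{N+1}$ corresponds to $\omega_0$ under $t:\V_0\simeq\V_{N+1}$. Its base change $\M_p$ is the local model. We let $\mathbb P(\E)$ denote the scheme of invertible quotients of $\E$. The quotients $\det(\V_i/\omega_i)$ embed $\M_t$ as a closed subscheme of $\prod_{i=0}^N\mathbb P(\Lambda^m\V_i)$. The open part $\M_t[t^{-1}]$ is the Grassmannian over $\Z[t,t^{-1}]$, which we call $\Gr$.

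For $s\in(c_i,c_{i+1}]$ put $\V(s)=\V_i$, and put $\V(s+n)=t\V(s)$. Let $\mathfrak A$ be the algebra of endomorphisms of $\V_0$ which preserve every $\V_i$. The map $\gamma\mapsto(\gamma e_s)_s$ is an isomorphism
\begin{equation}
\mathfrak A\simeq\V(1)\times\dots\times\V(n).
\end{equation}
Endomorphisms of the chain have the same description after any base change, because each basis vector of each $\V_i$ is the image of one of the $e_s\in\V(s)$ under the maps of the chain. So the automorphism group $\Pt$ of the chain is an open subscheme of the affine space (1), dense in every fibre. In particular it is smooth. The group $\K$ acts on $\M_p$ through $\mathcal P_p$.

\pg{2.2.1}For $I=\{s_1<\dots<s_m\}\subset(0,n]$ put
\[
e_I=e_{s_1}\wedge\dots\wedge e_{s_m},\qquad
\E_I=\V(s_1)\wedge\dots\wedge\V(s_m)\subset\Lambda^m\V_0 .
\]
Thus $\E_I$ is the image of $\bigotimes_j\V(s_j)$. It is spanned by elements of the form $t^\nu e_{I'}$ and contains $t^m\Lambda^m\V_0$, so it is free of full rank. The flat group $\Pt$ acts on it. We shall only use the sets
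\[
I(k,l)=(0,m-k]\cup(m-k+l,m+l]\qquad(0\le k\le m,\ 0\le l\le r).
\]
When $kl=0$ this is the set $I_0=(0,m]$. Let $\mathcal R$ be the family of these $mr+1$ sets.

\begin{stat}{Definition 2.2.2}
Let $\widehat\M_t$ be the schematic closure of $\Gr$ in $\prod_{I\in\mathcal R}\mathbb P(\E_I)$, where $\Gr$ is mapped to each factor by the Pl\"ucker embedding. Let $\widetilde\M_t$ be the normalization of $\widehat\M_t$.
\end{stat}

Since $\Pt$ is smooth, it acts on both schemes. It also acts on the tautological invertible quotients $\mathcal L_I$ of the $\E_I$, whose tensor product is ample. Let $\widehat W\subset\widehat\M_t$ be the affine open subscheme on which $e_I$ generates $\mathcal L_I$ for all $I\in\mathcal R$. Let $W\subset\widetilde\M_t$ be its normalization.

\begin{stat}{Proposition 2.2.3}
a) The identity of $\Gr$ extends to a projective $\Pt$-equivariant morphism $\widetilde\M_t\to\M_t$, which is an isomorphism where $t$ is invertible.

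b) The action morphism $\Pt\times_{\mathbb A^1_t}W\to\widetilde\M_t$ is smooth and surjective.
\end{stat}

\begin{pf}
a) For $c=c_i$, $i\le N$, and $q\le n$ we have
\begin{equation}
\V(c+1)\wedge\dots\wedge\V(c+q)=\Lambda^q\V_i .
\end{equation}
Indeed each factor lies in $\V_i$, and if $c<w_1<\dots<w_q$ then $e_{w_j}\in\V(c+j)$. Hence $\Lambda^m\V_i$ equals $\E_{I(m,c)}$ if $c\le r$, and $t^{c-r}\E_{I(n-c,r)}$ if $c>r$. Projection onto these factors maps $\widehat\M_t$ to $\prod_i\mathbb P(\Lambda^m\V_i)$. It sends $\Gr$, and therefore its closure, into $\M_t$. Finally $\widehat\M_t[t^{-1}]=\Gr$ is already normal.

b) The morphism is smooth because $\Pt$ is. A point $x$ with values in an algebraically closed field $\kappa$ gives non-zero linear forms $\ell_I$ on the spaces $\E_I\otimes\kappa$. The point $\gamma^{-1}x$ lies in $W$ if and only if
\[
\ell_I(\gamma e_{s_1}\wedge\dots\wedge\gamma e_{s_m})\ne0\qquad\text{for all }I=\{s_1<\dots<s_m\}\in\mathcal R .
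\]
As $\bigotimes_j\V(s_j)\to\E_I$ is surjective, (1) shows that each left-hand side is a non-zero polynomial on $\mathfrak A\otimes\kappa$. So a general $\gamma\in\Pt(\kappa)$ satisfies all these conditions.
\end{pf}

Let $f_{k,l}$ be the rational function on $\Gr$ obtained by dividing the Pl\"ucker coordinate $e_{I(k,l)}$ by $e_{I_0}$. It equals $1$ if $kl=0$. Let $\Gamma$ be the multiplicative group generated by $t$ and the $f_{k,l}$. The next statement is proved in section 3.

\begin{stat}{Proposition 2.2.4}
The functions $t$ and $f_{k,l}$ $(k,l\ge1)$ are algebraically independent. One has $\widehat W=\Spec\Z[Q]$ for a finitely generated monoid $Q\subset\Gamma$ such that $t\in Q$ and $Q[t^{-1}]=\Gamma$.
\end{stat}

Thus $W$ is a normal affine embedding $\Tb$ of the torus $T=\Spec\Z[\Gamma]$, and $\Tb[t^{-1}]=T$. The characters $f_{k,l}$ identify the kernel $T'$ of $t$ with $\mathbb G_{\mathrm m}^{mr}$.

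\begin{stat}{Reduction principle 2.2.5}
Granting 2.2.4, the scheme $X=\widetilde\M_t$ has a $\Pt$-invariant toroidal diagram with values in $\Tb$.
\end{stat}

\begin{pf}
Let $X^\vee$ be the $T'$-torsor of families $(\tau_{k,l})_{k,l\ge1}$, where $\tau_{k,l}$ is a generator of $\mathcal L_{I(k,l)}\otimes\mathcal L_{I_0}^{-1}$. Over $\Gr$ all the $\mathcal L_I$ are equivariantly identified with $\det(\V_0/\omega_0)$. So the $\tau_{k,l}$ become $\Pt$-invariant invertible functions on $X^\vee[t^{-1}]$. The formulas $\phi^*t=t$ and $\phi^*f_{k,l}=\tau_{k,l}$ define a $\Pt$-invariant and $T'$-equivariant morphism $\phi:X^\vee[t^{-1}]\to T$.

The generators $e_{I(k,l)}\otimes e_{I_0}^{-1}$ trivialize the restriction $W^\vee$ of the torsor to $W$. In this trivialization $\phi$ is given by the action $T'\times\Tb\to\Tb$, which is everywhere defined and smooth.

By 2.2.3, the morphism $\Pt\times_{\mathbb A^1_t}W^\vee\to X^\vee$ is a smooth surjection. By invariance, its composite with $\phi$ is the projection to $W^\vee$ followed by $\phi|_{W^\vee}$. Divisibility of a function by a power of $t$ can be tested on a faithfully flat cover. Hence $\phi^*\mathcal O(\Tb)$ consists of regular functions, and $\phi$ extends to a morphism $X^\vee\to\Tb$. This extension is smooth because the composite is.
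\end{pf}

Setting $t=p$ and applying 2.1.2 gives Theorems B and A in the unitary case.

\pg{2.3}The symplectic case

\medskip
We keep the notation of 2.2, with $n=2g$, $r=m=g$ and $c_N=g$. Put $e'_i=e_{2g+1-i}$. Let $F$ and $F'$ be the free modules with bases $(e_i)_{i\le g}$ and $(e'_i)_{i\le g}$, so that
\[
\V_0=F\oplus F',\qquad\V_N=tF\oplus F'.
\]
Give $\V_0$ the alternating form for which $F$ and $F'$ are isotropic and $\langle e_i,e'_j\rangle=\delta_{ij}$. Give $\V_N$ the form $t^{-1}\langle\ ,\ \rangle$. Both forms are perfect. Let $\LL_t\subset\M_t$ be the closed subscheme on which $\omega_0$ and $\omega_N$ are isotropic. The symplectic local model, called $\M_p$ in section 1, is $\LL_p$. The group $\K$ acts through $\mathcal P_p$, by similitudes.

\begin{stat}{Definition 2.3.1}
Let $\widetilde\LL_t$ be the schematic closure in $\widetilde\M_t$ of the Lagrangian Grassmannian $\LL_t[t^{-1}]$.
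\end{stat}

The morphism $\widetilde\LL_t\to\LL_t$ is projective, and it is an isomorphism where $t$ is invertible. Let $\Omega\subset\widetilde\M_t$ be the open subscheme on which the two maps
\[
F\otimes\mathcal O\to\V_0/\omega_0,\qquad F'\otimes\mathcal O\to\V_N/\omega_N
\]
are isomorphisms, and put $\Omega'=\Omega\cap\widetilde\LL_t$. The group $H=\mathrm{GL}_g$, acting on $F'$ and fixing $F$, preserves the chain and preserves $\Omega$.

\begin{stat}{Proposition 2.3.2}
The action morphism $H\times\Omega'\to\Omega$ is smooth.
\end{stat}

\begin{pf}
On $\Omega$, let $Z$ be the matrix of $\V_N/\omega_N\to\V_0/\omega_0$ in the bases $(e'_i)$ and $(e_i)$. Then $\omega_0=\{y-Zy\mid y\in F'\}$, so $Z(h^{-1}x)=Z(x)h$ for $h\in H$. Where $t$ is invertible, $Z$ is invertible and $\Omega'$ is defined by the symmetry of $Z$. The automorphism $(h,x)\mapsto(h,hx)$ of $H\times\Omega$ therefore carries $H\times\Omega'$ onto the schematic closure $\Sigma$ of
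\[
\{(h,x)\in H\times\Omega[t^{-1}]\mid Z(x)h\text{ is symmetric}\}.
\]
We must show that $\Sigma$ is smooth over $\Omega$.

By (2), $\E_{I(k,k)}=\Lambda^{g-k}\V_0\wedge\Lambda^k\V_N$. Its image in $\det(\V_0/\omega_0)\simeq\mathcal O$ generates the ideal $\mathfrak d_k(Z)$ of minors of size $k$. The map to $\mathcal O$ factors through $\mathcal L_{I(k,k)}$, since it does so generically and $\Omega$ is integral. So every $\mathfrak d_k(Z)$ is invertible. It follows that, locally on $\Omega$,
\[
Z=G_1\,\mathrm{diag}(a_1,\dots,a_g)\,G_2,\qquad G_1,G_2\text{ invertible},\quad a_1\mid a_2\mid\dots\mid a_g .
\]
Indeed, some entry $a_1$ generates $\mathfrak d_1(Z)$, and row and column operations bring $Z$ to the form $a_1\,\mathrm{diag}(1,Z_1)$. As $\mathfrak d_{k+1}(Z)=a_1^{k+1}\mathfrak d_k(Z_1)$, induction applies to $Z_1$.

Put $h'=G_2\,h\,{}^{\mathrm t}G_1^{-1}$. Where $t$ is invertible, $Zh$ is symmetric if and only if
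\[
h'_{ij}=(a_j/a_i)\,h'_{ji}\qquad(i<j).
\]
These equations make sense without inverting $t$, and they cut out an open subscheme of a vector bundle over $\Omega$. This scheme has no $t$-torsion, so it is $\Sigma$.
\end{pf}

\begin{stat}{Reduction principle 2.3.3}
The diagram of 2.2.5 restricts to a toroidal diagram for $\widetilde\LL_t$.
\end{stat}

\begin{pf}
We have to show that $\phi$ remains smooth on the restricted torsor $\widetilde\LL_t^\vee$. By 2.3.2 the composite $H\times\Omega'^\vee\to\Omega^\vee\to\Tb$ is smooth. As $\phi$ is $H$-invariant, it is smooth on $\Omega'^\vee$.

For symmetric $g\times g$ matrices $\sigma,\sigma'$, consider the symplectic automorphisms
\[
u(\sigma)=\begin{pmatrix}1&0\\ \sigma&1\end{pmatrix},\qquad
u'(\sigma')=\begin{pmatrix}1&t\sigma'\\0&1\end{pmatrix}
\]
of $F\oplus F'$. They form two smooth subgroups of $\Pt$, which preserve $\widetilde\LL_t$. Let $x$ be a geometric point of $\widetilde\LL_t$. The subspaces $u(\sigma)^{-1}F$ fill a dense open subset of the Lagrangian Grassmannian of $\V_0$, so one of them is transversal to $\omega_0(x)$. In the same way, some $u'(\sigma')^{-1}F'$ is transversal to $\omega_N(x)$ in $\V_N$. Thus each of the two conditions defining $\Omega$ holds at $u(\sigma)u'(\sigma')x$ on a non-empty open subset of the affine space of pairs $(\sigma,\sigma')$. Both therefore hold for a general pair.

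So the smooth morphism $(\sigma,\sigma',y)\mapsto(u(\sigma)u'(\sigma'))^{-1}y$, with $y\in\Omega'^\vee$, is a surjection onto $\widetilde\LL_t^\vee$. Its composite with $\phi$ is $(\sigma,\sigma',y)\mapsto\phi(y)$, which is smooth.
\end{pf}

By 2.1.2 a), the scheme $\widetilde\LL_p$ is flat over $\Z_{(p)}$. It is thus the closure in $\widetilde\M_p$ of its generic fibre, and so it is stable under the flat group $\K$. Its diagram is $\K$-invariant, being the restriction of an invariant one. Now 2.1.2 gives Theorems B and A in the symplectic case.

\sect{3. --- Computation of the chart}

It remains to prove Proposition 2.2.4. The idea is that the ring of $\widehat W$ is obtained by differentiating the Pl\"ucker coordinates along $\mathfrak A$, and that their logarithmic derivatives are telescoping sums of monomials.

\pg{3.1}Let $v_1,\dots,v_n$ be the columns of an $m\times n$ matrix of indeterminates. Extend $e_s\mapsto v_s$ to a $\Z[t]$-linear map $v$ on $\V_0$. Define a linear map $\Delta:\Lambda^m\V_0\to\Z[t,v]$ by
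\[
\Delta(\xi_1\wedge\dots\wedge\xi_m)=\det(v(\xi_1),\dots,v(\xi_m)).
\]
Write $\Delta_I=\Delta(e_I)$ and $\Delta_{k,l}=\Delta_{I(k,l)}$. The function field of $\Gr$ is the subfield of $\Q(t,v)$ generated by $t$ and the ratios of maximal minors, and $f_{k,l}=\Delta_{k,l}/\Delta_{I_0}$. By the definition of a schematic closure, the ring of $\widehat W$ is the subring
\[
R=\Z[t]\bigl[\,\Delta(\xi)/\Delta_I\ :\ I\in\mathcal R,\ \xi\in\E_I\,\bigr].
\]

Each $\gamma\in\mathfrak A$ defines a $\Z[t]$-linear derivation $\partial_\gamma$ of $\Q(t,v)$, by $\partial_\gamma v(\xi)=v(\gamma\xi)$. The map $\gamma\mapsto\partial_\gamma$ is a homomorphism of Lie algebras, and
\begin{equation}
\partial_\gamma\Delta(\xi_1\wedge\dots\wedge\xi_m)=\sum_j\Delta(\xi_1\wedge\dots\wedge\gamma\xi_j\wedge\dots\wedge\xi_m).
\end{equation}
We write $\partial\log f$ for $\partial f/f$. By (3), $\partial_\gamma\log\Delta_I$ lies in $R$ for every $I\in\mathcal R$.

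Let $\epsilon_{u,w}$ be the endomorphism which sends $e_u$ to $e_w$ and kills the $e_s$ with $s\not\equiv u\bmod n$. By (1), the $\epsilon_{u,w}$ with $u\in(c_i,c_{i+1}]$ and $w\in(c_i,c_i+n]$ form a basis of $\mathfrak A$. For these $|w-u|<n$, so $\epsilon_{u,w}=[\epsilon_{s,w},\epsilon_{u,s}]$ whenever $s$ lies strictly between $u$ and $w$. Hence $\mathfrak A$ is generated, as a Lie algebra over $\Z[t]$, by
\begin{equation}
\epsilon_{s,s},\quad\epsilon_{s,s+1}\quad(1\le s\le n),\qquad\epsilon_{s+1,s}\quad(1\le s<n,\ s\notin C).
\end{equation}
Let $U_s$ and $D_s$ be the derivations attached to $\epsilon_{s,s+1}$ and $\epsilon_{s+1,s}$. In a minor, $U_s$ replaces $v_s$ by $v_{s+1}$ (where $v_{n+1}=tv_1$), and $D_s$ replaces $v_{s+1}$ by $v_s$.

For $1\le k\le m$ and $1\le l\le r$, define elements of $\Gamma$ by
\[
x_{k,l}=\frac{f_{k,l}}{f_{k-1,l-1}},\qquad y_{k,l}=\frac{f_{k,l-1}\,f_{k-1,l}}{f_{k,l}\,f_{k-1,l-1}}.
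\]

\begin{stat}{Lemma 3.2}
For $1\le k\le m$ and $1\le l\le r$ one has
\begin{align*}
&\mathrm{(a)}& U_{m+l}\log(\Delta_{k,l}/\Delta_{k-1,l})&=\pm\,x_{k,l+1}/x_{k,l}&&(l<r),\\
&\mathrm{(b)}& U_{m-k}\log(\Delta_{k,l}/\Delta_{k,l-1})&=\pm\,x_{k+1,l}/x_{k,l}&&(k<m),\\
&\mathrm{(c)}& D_{m-k+l}\log(\Delta_{k,l}/\Delta_{k-1,l-1})&=\pm\,y_{k,l}&&(m-k+l\notin C),\\
&\mathrm{(d)}& U_m\log\Delta_{I_0}=x_{1,1},\qquad U_n\log\Delta_{m,r}&=\pm\,t/x_{m,r}.
\end{align*}
Moreover, for $I\in\mathcal R$, every $U_s\log\Delta_I$ and every $D_s\log\Delta_I$ $(s\notin C)$ is an integral linear combination of the right-hand sides.
\end{stat}

\begin{pf}
Formula (d), and the cases in which the denominator on the left is $\Delta_{I_0}$, are read off from the definition of $I(k,l)$:
\begin{gather*}
U_m\Delta_{I_0}=\Delta_{1,1},\qquad U_n\Delta_{m,r}=\pm t\Delta_{m-1,r-1},\\
U_{m+l}\Delta_{1,l}=\Delta_{1,l+1},\qquad U_{m-k}\Delta_{k,1}=\Delta_{k+1,1},\\
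D_{m-1+l}\Delta_{1,l}=\Delta_{1,l-1},\qquad D_{m-k+1}\Delta_{k,1}=\Delta_{k-1,1}.
\end{gather*}
Here we also use that $\Delta_{I_0}$ is killed by all the $U_s$ and $D_s$ except $U_m$.

For the other cases, let $J$ be a set of $m-2$ indices and put $[\alpha,\beta]=\det((v_s)_{s\in J},v_\alpha,v_\beta)$. Let $\partial$ replace $v_u$ by $v_w$, where $u\notin J\cup\{\alpha,\beta\}$. The three-term Pl\"ucker relation gives
\[
\partial\log\frac{[u,\alpha]}{[u,\beta]}
=\frac{[w,\alpha][u,\beta]-[w,\beta][u,\alpha]}{[u,\alpha][u,\beta]}
=\pm\frac{[u,w][\alpha,\beta]}{[u,\alpha][u,\beta]}.
\]
Write $I(k,l)=(0,a]\cup(i,j]$, with $a=m-k$, $i=m-k+l$ and $j=m+l$. Make the following choices.
\[
\begin{array}{c|c|cc|cc|cc}
&J&u&w&\alpha&\beta&J\cup\{u,w\}&J\cup\{\alpha,\beta\}\\ \hline
\mathrm{(a)}&(0,a]\cup(i+1,j-1]&j&j+1&i+1&a+1&I(k,l+1)&I(k-1,l-1)\\
\mathrm{(b)}&(0,a-1]\cup(i,j-1]&a&a+1&j&i&I(k-1,l-1)&I(k+1,l)\\
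\mathrm{(c)}&(0,a]\cup(i+1,j-1]&i+1&i&j&a+1&I(k,l-1)&I(k-1,l)
\end{array}
\]
In each line $J\cup\{u,\alpha\}=I(k,l)$, while $J\cup\{u,\beta\}$ is respectively $I(k-1,l)$, $I(k,l-1)$ and $I(k-1,l-1)$. This proves (a), (b) and (c).

Finally, $U_s$ kills $\Delta_I$ unless $s\in I$ and $s+1\notin I$ (modulo $n$), and $D_s$ kills $\Delta_I$ unless $s+1\in I$ and $s\notin I$. Apart from (d), this leaves only $U_{m+l}$ $(l<r)$, $U_{m-k}$ $(k<m)$ and $D_{m-k+l}$, acting on $\Delta_{k,l}$ with $k,l\ge1$. Their logarithmic derivatives are obtained by summing (a) with $l$ fixed, (b) with $k$ fixed, or (c) with $l-k$ fixed, until the denominator is $\Delta_{I_0}$.
\end{pf}

\pg{3.3}\textit{Proof of Proposition 2.2.4.} Let $Q\subset\Gamma$ be the monoid generated by the right-hand sides of 3.2, taken without their signs. Let $R'$ be the subring of $\Q(t,v)$ generated by $Q$. Multiplying the generators (a), (b), (d) along increasing paths in the grid of pairs $(k,l)$, we see that $Q$ contains $x_{k,l}$ and $t/x_{k,l}$, hence $t$. Since $t$ and the $x_{k,l}$ generate $\Gamma$, we get $Q[t^{-1}]=\Gamma$.

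The left-hand sides of 3.2 lie in $R$, so $R'\subset R$.

For the converse, consider the $\gamma\in\mathfrak A$ such that $\partial_\gamma$ preserves $R'\Delta_I$ for all $I\in\mathcal R$. They form a Lie subalgebra over $\Z[t]$. If $\gamma$ is one of the generators (4), then all the $\partial_\gamma\log\Delta_I$ lie in $R'$: this is 3.2, except for $\epsilon_{s,s}$, where the value is $0$ or $1$. Consequently $\partial_\gamma\log(q\Delta_I)\in R'$ for every $q\in Q$, so $\gamma$ belongs to the subalgebra. Hence $R'\Delta_I$ is stable under all of $\mathfrak A$.

Fix $I=\{s_1<\dots<s_m\}\in\mathcal R$. We show by induction on $j$ that
\[
\Delta(\xi_1\wedge\dots\wedge\xi_j\wedge e_{s_{j+1}}\wedge\dots\wedge e_{s_m})\in R'\Delta_I
\qquad\text{for all }\xi_1\in\V(s_1),\dots,\xi_j\in\V(s_j).
\]
This is clear for $j=0$. For $j>0$, let $\gamma\in\mathfrak A$ send $e_{s_j}$ to $\xi_j$ and the other basis vectors to $0$. Apply $\partial_\gamma$ to $\Delta(\xi_1\wedge\dots\wedge\xi_{j-1}\wedge e_{s_j}\wedge\dots\wedge e_{s_m})$. The result lies in $R'\Delta_I$. By (3), it is the required element plus terms in which one $\xi_i$, $i<j$, is replaced by $\gamma\xi_i\in\V(s_i)$. These terms are covered by the induction hypothesis. The case $j=m$ says that $\Delta(\E_I)\subset R'\Delta_I$. Thus $R=R'$.

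In particular the $mr+1$ functions $t$ and $f_{k,l}$ generate the function field of $\Gr$, which has transcendence degree $mr+1$ over $\Q$. They are therefore algebraically independent, and $R$ is the monoid algebra $\Z[Q]$. This proves 2.2.4, and with it Theorems A and B.\hfill$\square$

\sect{4. --- Complements and remarks}

\pg{4.1}By (2), each $\E_I$ with $I\in\mathcal R$ has the form
\[
\Lambda^a\V_0\wedge\Lambda^b\V_i\wedge\Lambda^c\V_{i+1},\qquad a+b+c=m.
\]
So the resolution depends only on the numbered chain $(\V_i)$ which defines the local model. The basis $(e_s)$ serves only to single out the chart.

If the lattices are placed at the vertices of a polygon, we use only the triangles $(\V_0,\V_i,\V_{i+1})$ of one triangulation. Lafforgue's compactification involves all the vertices at once, and three vertices is a case in which his smoothness theorem holds. Since $\V_0$ plays a special role here, we make no claim about the additional symmetries, outside $\K$, which are discussed in [G~2, 4.2].

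\pg{4.2}Let $X$ be one of the resolutions of Theorems A and B. A projective subdivision of the cone of $\Tb$ gives a toric modification $\Tb_1\to\Tb$. Then
\[
X_1=(X^\vee\times_{\Tb}\Tb_1)/T'
\]
is a projective resolution of $X$, because $\Tb[t^{-1}]=T$. It has a toroidal diagram with values in $\Tb_1$, and it is $\K$-equivariant in the case of Theorem B.

For a subdivision into regular cones, $X_1$ is, locally for the smooth topology, of the form $z_0^{\nu_0}\cdots z_a^{\nu_a}=p$. It is then regular and its special fibre has normal crossings, as predicted by a conjecture of Pappas (see [YZZ~2]).

By [KKMS, ch.~III], some multiple $\nu\Pi$ of any rational polytope $\Pi$ has a projective triangulation into unimodular lattice simplices. Take for $\Pi$ the slice of the cone of $\Tb$ on which the linear form $t$ equals $1$. The same construction, made over $\Z[t^{1/\nu}]$, gives a semi-stable resolution over $\Z_{(p)}[p^{1/\nu}]$.

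\begin{stat}{Proposition 4.3}
If $K_p$ is an Iwahori subgroup, then in both cases $\mathcal S$ has a projective semi-stable resolution over $\Z_{(p)}$, and the local model has a $\K$-equivariant one.
\end{stat}

\begin{pf}
Let $Q_0$ be the monoid generated by the monomials (a), (b), (d), and let $\Tb_0$ be the corresponding normal torus embedding. Write $\eta_{k,l}$ and $\theta$ for the linear forms on cocharacters given by the basis $x_{k,l}$, $t$ of $\Gamma$. The cone of $\Tb_0$ is defined by the conditions that $0\le\eta_{k,l}\le\theta$ and that $\eta_{k,l}$ is non-decreasing in $k$ and in $l$. As in [S], the hyperplanes $\eta_\alpha=\eta_\beta$ cut it into the cones
\[
0\le\eta_{\alpha_1}\le\dots\le\eta_{\alpha_{mr}}\le\theta,
\]
one for each total order on the grid which refines the product order. These cones are the domains of linearity of the convex function $\sum|\eta_\alpha-\eta_\beta|$, so the subdivision is projective. Its charts are affine spaces with coordinates
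\[
x_{\alpha_1},\quad x_{\alpha_2}/x_{\alpha_1},\quad\dots,\quad t/x_{\alpha_{mr}},
\]
whose product is $t$. By 4.2 it is now enough to see that $\Tb$ is open in $\Tb_0$.

In the unitary case $C=\{0,\dots,n\}$, so $Q=Q_0$. In the symplectic case $C=\{0,\dots,g,2g\}$, so $Q$ is generated by $Q_0$ and the $y_{k,l}$ with $k<l$. For $0\le k<l$ put
\[
\rho_{k,l}=\frac{f_{k,l}}{f_{k,l-1}}=\prod_{j=0}^{k-1}\frac{x_{k-j,\,l-j}}{x_{k-j,\,l-j-1}}\in Q_0 .
\]
Then $y_{k,l}=\rho_{k-1,l}/\rho_{k,l}$ and $\rho_{k,l}^{-1}=y_{1,l}\cdots y_{k,l}$. So $Q$ is obtained from $Q_0$ by inverting the $\rho_{k,l}$.
\end{pf}

\sect{Bibliography}

\begin{list}{}{\setlength{\leftmargin}{19mm}\setlength{\labelwidth}{17mm}\setlength{\itemsep}{1pt}}
\item[{[dJ]}] A. J. de Jong. --- The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure, \textsl{J. Algebraic Geom.} \textbf{2} (1993), 667--688.
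\item[{[F 1]}] G. Faltings. --- Explicit resolution of local singularities of moduli-spaces, \textsl{J. reine angew. Math.} \textbf{483} (1997), 183--196.
\item[{[F 2]}] G. Faltings. --- Toroidal resolutions for some matrix singularities, in \textsl{Moduli of abelian varieties}, Progr. Math. \textbf{195} (2001), 157--184.
\item[{[G 1]}] A. Genestier. --- Un mod\`ele semi-stable de la vari\'et\'e de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$, \textsl{Compositio Math.} \textbf{123} (2000), 303--328.
\item[{[G 2]}] A. Genestier. --- A toro\"\i dal resolution for the bad reduction of some Shimura varieties, arXiv:math/9912054.
\item[{[Go]}] F. Gora. --- Local models, Mustafin varieties and semi-stable resolutions, arXiv:1912.12492.
\item[{[GS]}] A. Goncharov and L. Shen. --- Geometry of canonical bases and mirror symmetry, \textsl{Invent. Math.} \textbf{202} (2015), 487--633.
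\item[{[K]}] K. Kato. --- Logarithmic structures of Fontaine--Illusie, in \textsl{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press (1989), 191--224.
\item[{[Kam]}] J. Kamnitzer. --- Hives and the fibres of the convolution morphism, \textsl{Selecta Math.} \textbf{13} (2007), 483--496.
\item[{[KKMS]}] G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat. --- \textsl{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer (1973).
\item[{[KT]}] A. Knutson and T. Tao. --- The honeycomb model of $\mathrm{GL}_n(\mathbb C)$ tensor products I, \textsl{J. Amer. Math. Soc.} \textbf{12} (1999), 1055--1090.
\item[{[L 1]}] L. Lafforgue. --- Pavages des simplexes, sch\'emas de graphes recoll\'es et compactification des $\mathrm{PGL}_r^{n+1}/\mathrm{PGL}_r$, \textsl{Invent. Math.} \textbf{136} (1999), 233--271; erratum, \textbf{145} (2001), 619--620.
\item[{[L 2]}] L. Lafforgue. --- \textsl{Chirurgie des grassmanniennes}, CRM Monograph Series \textbf{19}, Amer. Math. Soc. (2003).
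\item[{[MR]}] B. Marsh and K. Rietsch. --- The $B$-model connection and mirror symmetry for Grassmannians, \textsl{Adv. Math.} \textbf{366} (2020).
\item[{[RW]}] K. Rietsch and L. Williams. --- Newton--Okounkov bodies, cluster duality, and mirror symmetry for Grassmannians, \textsl{Duke Math. J.} \textbf{168} (2019), 3437--3527.
\item[{[RZ]}] M. Rapoport and Th. Zink. --- \textsl{Period spaces for $p$-divisible groups}, Ann. of Math. Studies \textbf{141}, Princeton Univ. Press (1996).
\item[{[S]}] R. Stanley. --- Two poset polytopes, \textsl{Discrete Comput. Geom.} \textbf{1} (1986), 9--23.
\item[{[YZZ 1]}] J. Yang, I. Zachos and Z. Zhao. --- On semi-stable integral models for Shimura varieties, arXiv:2608.07105.
\item[{[YZZ 2]}] J. Yang, I. Zachos and Z. Zhao. --- Regular integral models of Shimura varieties and a conjecture of Pappas, arXiv:2610.09475.
\end{list}

\end{document}
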